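\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\qq}{\mathbb Q}
\newcommand{\zz}{\mathbb Z}
\newcommand{\hh}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\U}{\mathrm U}
\newcommand{\e}{\mathbf e}
\newcommand{\bs}{\mathbf s}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
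\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The stable range for the cohomology of Siegel modular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Borel's stability theorem and its refinements, the cohomology of a finite index subgroup of $\Sp_{2g}(\zz)$, with coefficients in any algebraic representation, is stable in degrees less than $g$. We determine the exact range. The first degree in which stability fails for some coefficients is always either $g$ or $2g-2$. For the principal congruence subgroup of level $\ell$, it is $2g-2$ if $-1$ is a square modulo $\ell$, and $g$ otherwise. This nearly doubles the known range for $\Sp_{2g}(\zz)$, for its level $2$ subgroup and for the theta subgroup. For an arbitrary subgroup of finite index, we describe all cohomology in degrees less than $2g-2$ in terms of Chern classes and holomorphic modular forms of singular weight. As an application, the cohomology of $\A_g$ and of all fiber powers of the universal abelian variety is tautological in these degrees.
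\end{abstract}

\maketitle

\section{Introduction}

The most accessible cohomology classes on the moduli space $\A_g$ of principally polarized abelian varieties are the Chern classes $c_i$ of the Hodge bundle. Those of even index are polynomials in those of odd index, so we set
\[
R^*=\cc[c_1,c_3,c_5,\ldots],\qquad \deg c_i=2i.
\]
Let $g\geq2$, let $\Gamma$ be a subgroup of finite index in $\Gamma_g=\Sp_{2g}(\zz)$, and let $V$ be a complex algebraic representation of $\Sp_{2g}$. The Chern classes define a map
\begin{equation}\label{eq:borel}
R^k\otimes V^{\Sp_{2g}}\longrightarrow H^k(\Gamma,V).
\end{equation}
Borel proved that this map is an isomorphism when $k$ is small compared with $g$ \cite{Bor74,Bor81}. In particular, nontrivial irreducible representations have no cohomology in low degree. Define the \emph{stable range} $s(\Gamma)$ to be the smallest $k$ such that \eqref{eq:borel} fails to be an isomorphism for some $V$.

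The best general bound is $s(\Gamma)\geq g$; see Tshishiku \cite{Tsh} and Li--Sun \cite{LS}. No better bound holds for all $\Gamma$ at once, because sufficiently small subgroups have unstable classes in degree $g$. This leaves open the value of $s(\Gamma)$ for a given group, such as $\Gamma_g$ itself. Our first theorem determines it for the standard families. Write $\Gamma_g(\ell)$ for the principal congruence subgroup of level $\ell$, and $\Gamma_{g,0}(\ell)$ for the subgroup of matrices whose lower left $g\times g$ block is divisible by $\ell$.

\begin{theorem}\label{thm:main}
Let $g\geq2$ and $\ell\geq1$.
\begin{enumerate}
\item[(a)] For every subgroup $\Gamma\subset\Gamma_g$ of finite index, $s(\Gamma)$ is either $g$ or $2g-2$.
\item[(b)] We have
\[
s(\Gamma_g(\ell))=\begin{cases}2g-2&\text{if $-1$ is a square modulo $\ell$,}\\ g&\text{otherwise.}\end{cases}
\]
In the first case, $s(\Gamma)=2g-2$ for every $\Gamma$ between $\Gamma_g(\ell)$ and $\Gamma_g$.
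\item[(c)] We have $s(\Gamma_{g,0}(\ell))=2g-2$.
\end{enumerate}
\end{theorem}

Thus the stable range is $2g-2$ at levels $1,2,5,10,13,\ldots$, and it is $g$ at levels $3,4,6,7,8,\ldots$. The theta subgroup contains $\Gamma_g(2)$, so its stable range is $2g-2$.

The dichotomy in (a) comes from a description of all cohomology below degree $2g-2$. Let $V_\lambda$ be the irreducible representation of highest weight $\lambda=(\lambda_1\geq\cdots\geq\lambda_g\geq0)$. For $a\geq0$, let $M_a(\Gamma)$ be the space of square-integrable holomorphic Siegel modular forms for $\Gamma$ of weight
\[
\Sym^{a+g}(\cc^g)\otimes\det .
\]

\begin{theorem}\label{thm:structure}
Let $\Gamma\subset\Gamma_g$ have finite index and let $k<2g-2$. If $\lambda_2>0$, then $H^k(\Gamma,V_\lambda)=0$. If $\lambda=(a,0,\ldots,0)$, then
\[
H^k(\Gamma,V_\lambda)\cong\Big(R^k\otimes V_\lambda^{\Sp_{2g}}\Big)\oplus\Big(R^{k-g}\otimes\big(M_a(\Gamma)\oplus\overline{M_a(\Gamma)}\big)\Big),
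\]
where the first summand is included by \eqref{eq:borel}.
\end{theorem}

We prove this by comparison with $L^2$-cohomology. The two theories agree in degrees less than $g$ because the boundary of the Satake compactification has codimension $g$. It turns out that the largest boundary stratum contributes nothing until much later.

\begin{theorem}\label{thm:L2}
For all $\Gamma$ and $V$ as above, the natural map $H^k_{(2)}(\Gamma,V)\to H^k(\Gamma,V)$ is an isomorphism for $k\leq2g-2$ and is injective for $k=2g-1$.
\end{theorem}

In degree $2g-2$, elliptic cusp forms give unstable classes already at level one.

\begin{theorem}\label{thm:sharp}
Let $\lambda=(a,a,0,\ldots,0)$, where $a\geq0$ and $a+g$ is even and at least $6$. Then, for every $\Gamma\subset\Gamma_g$ of finite index, the map \eqref{eq:borel} is not surjective for $k=2g-2$ and $V=V_\lambda$.
\end{theorem}

Finally, we record what these results say about moduli spaces. Let $\X_g^n$ be the $n$-fold fiber power of the universal abelian variety over the stack $\A_g$, with $\X_g^0=\A_g$.

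\begin{corollary}\label{cor:Ag}
For $k<2g-2$, we have $H^k(\A_g,\cc)=R^k$. For every $n$, all classes in $H^k(\X_g^n,\cc)$ with $k<2g-2$ are polynomials in the $c_i$ and in divisor classes. If $g\geq6$ is even, then $H^{2g-2}(\A_g,\cc)$ is not spanned by polynomials in the $c_i$.
\end{corollary}

\begin{remark}
The closest earlier result is due to Ta\"ibi \cite[Appendix]{HT}. Using Arthur's classification, he showed that the intersection cohomology of the Satake compactification of $\A_g$ is tautological in degrees less than $2g-2$. Local systems at level one are studied by the same method in work of Canning, Petersen and Ta\"ibi \cite{CPT}. Here we treat ordinary cohomology at all levels, and we do not use Arthur's classification. General comparisons of $L^2$-cohomology with ordinary cohomology, by way of Eisenstein series, are given by Franke \cite{Fra} and Grobner \cite{Gro}.

Our treatment of $M_a(\Gamma)$ follows the principle that modular forms of singular weight are theta series, developed by Freitag \cite{Fre}, Howe \cite{How} and Weissauer \cite{Wei}. At level one, the vanishing of $M_a(\Gamma)$ is contained in their work. Theorem \ref{thm:sharp} is proved by Langlands's method of residues. The representations involved also appear in Ta\"ibi's description, and for $g=2$ in work of Kim \cite{Kim} and Petersen \cite{Pet}.
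\end{remark}

\subsection{Outline}
In Section \ref{sec:L2}, we compute $L^2$-cohomology in degrees less than $2g-2$ from the Vogan--Zuckerman classification. In Section \ref{sec:boundary}, we show that the boundary makes no contribution in this range, proving Theorems \ref{thm:structure} and \ref{thm:L2}. In Section \ref{sec:forms}, we decide for which levels the spaces $M_a(\Gamma)$ vanish. In Section \ref{sec:sharp}, we construct the classes of Theorem \ref{thm:sharp}. We deduce Theorem \ref{thm:main} and Corollary \ref{cor:Ag} in Section \ref{sec:end}.

\section{Square-integrable cohomology in low degree}\label{sec:L2}

\subsection{Notation and conventions}
Let $G=\Sp_{2g}(\rr)$ and $K=\U(g)$, and let $\hh_g=G/K$ be the Siegel upper half space. The complexified Lie algebra of $G$ is $\fg=\mathfrak k\oplus\fp$, and $\fp=\fp^+\oplus\fp^-$. The weights of $\fp^+$ are the $\varepsilon_i+\varepsilon_j$ with $i\leq j$. By \cite{BMS}, every subgroup $\Gamma\subset\Gamma_g$ of finite index contains $\Gamma_g(N)$ for some $N\geq3$.

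By the theorem of Borel and Casselman \cite{BC}, we have
\begin{equation}\label{eq:BC}
H^k_{(2)}(\Gamma,V)=\bigoplus_\pi H^k(\fg,K;\pi\otimes V)^{\oplus m_\Gamma(\pi)}.
\end{equation}
Here $\pi$ runs over the irreducible unitary representations of $G$, and $m_\Gamma(\pi)$ is the multiplicity of $\pi$ in the discrete part of $L^2(\Gamma\backslash G)$.

The trivial representation contributes $H^k(LG_g,\cc)\otimes V^{\Sp_{2g}}$, where $LG_g$ is the Lagrangian Grassmannian. The ring $H^*(LG_g,\cc)$ agrees with $R^*$ in degrees at most $2g$. In those degrees, the map from this summand to $H^k(\Gamma,V)$ is \eqref{eq:borel}.

\subsection{The nontrivial representations}
We recall the results of Vogan and Zuckerman \cite[Theorems 5.3, 5.5 and 5.6]{VZ}. The irreducible unitary representations $\pi$ with $H^*(\fg,K;\pi\otimes V_\lambda)\neq0$ are the modules $A_\fq(\lambda)$. Here $\fq=\fl\oplus\fu$ is a $\theta$-stable parabolic subalgebra such that $V_\lambda^{\fu}$ is one-dimensional. Let $\lambda'$ be the weight of $V_\lambda^\fu$, let $L\subset G$ be the Levi subgroup attached to $\fl$, and put $d(\fq)=\dim(\fu\cap\fp)$. Then
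\begin{equation}\label{eq:VZ}
H^k(\fg,K;A_\fq(\lambda)\otimes V_\lambda)\cong H^{k-d(\fq)}(\fl,L\cap K;\cc).
\end{equation}
The module $A_\fq(\lambda)$ contains the $K$-type whose highest weight $\mu$ is the sum of $\lambda'$ and all the weights of $\fu\cap\fp$. The highest weight of any other $K$-type is obtained from $\mu$ by adding a nonnegative integer combination of weights of $\fu\cap\fp$.

\begin{lemma}\label{lem:VZ}
Let $\pi$ be a nontrivial irreducible unitary representation of $G$ such that $H^k(\fg,K;\pi\otimes V_\lambda)\neq0$ for some $k<2g-2$. Then $\lambda=(a,0,\ldots,0)$, and $\pi$ is either the irreducible lowest weight module $\pi_a$ with lowest $K$-type $(a+g+1,1,\ldots,1)$, or its complex conjugate. For both modules, $H^k(\fg,K;\pi\otimes V_\lambda)\cong R^{k-g}$ for all $k<2g-2$.
\end{lemma}

\begin{proof}
Write $\pi=A_\fq(\lambda)$. The subalgebra $\fq$ is defined by a vector $x\in\rr^g$: the roots of $\fu$ are those that are positive on $x$. If $x$ has $r$ nonzero entries, then
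\[
L\cong\prod_i\U(p_i,q_i)\times\Sp_{2g-2r}(\rr),\qquad\sum_i(p_i+q_i)=r.
\]
Since $2d(\fq)=\dim\fp-\dim(\fl\cap\fp)$, we find
\begin{equation}\label{eq:d}
d(\fq)=rg-\binom r2-\sum_ip_iq_i\ \geq\ rg-\binom r2-\frac{r^2}4.
\end{equation}
The right-hand side is concave in $r$. Its value at $r=2$ is $2g-2$, and its value at $r=g$ is $2g-2+(g-2)(g-4)/4>2g-3$. Hence $d(\fq)\geq2g-2$ whenever $r\geq2$. The case $r=0$ gives the trivial representation, so we must have $r=1$.

Up to conjugation by $K$ and complex conjugation, we may take $x=(1,0,\ldots,0)$. Then $L=\U(1)\times\Sp_{2g-2}(\rr)$, which forces $\lambda=(a,0,\ldots,0)$. The weights of $\fu\cap\fp$ are $\varepsilon_1+\varepsilon_j$ for $1\leq j\leq g$. Thus every $K$-type of $\pi$ has highest weight
\begin{equation}\label{eq:Ktypes}
(a+g+1,1,\ldots,1)+\sum_{j=1}^gn_j(\varepsilon_1+\varepsilon_j),\qquad n_j\geq0.
\end{equation}
Considering the action of the center of $K$, we see that $\fp^-$ kills the $K$-type with all $n_j=0$. So $\pi=\pi_a$. Finally, $d(\fq)=g$, and \eqref{eq:VZ} identifies the cohomology with $H^{k-g}(LG_{g-1},\cc)=R^{k-g}$.
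\end{proof}

Under the usual dictionary between modular forms and functions on $\Gamma\backslash G$, holomorphic forms are those killed by $\fp^-$. A nonzero element of $M_a(\Gamma)$ therefore generates a unitary lowest weight module with the same lowest $K$-type as $\pi_a$, and such a module is isomorphic to $\pi_a$. Hence $m_\Gamma(\pi_a)=\dim M_a(\Gamma)$. Together with \eqref{eq:BC} and Lemma \ref{lem:VZ}, this gives the following.

\begin{proposition}\label{prop:L2}
Theorem \ref{thm:structure} holds with $H^k_{(2)}(\Gamma,V_\lambda)$ in place of $H^k(\Gamma,V_\lambda)$.
\end{proposition}

\section{The boundary and proof of Theorems \ref{thm:structure} and \ref{thm:L2}}\label{sec:boundary}

By Proposition \ref{prop:L2}, Theorem \ref{thm:structure} follows from Theorem \ref{thm:L2}. To prove the latter, we may assume that $V=V_\lambda$. Taking invariants under a finite group, we may also assume that $\Gamma=\Gamma_g(N)$ with $N\geq3$.

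\subsection{Reduction to the first boundary stratum}
Let $j\colon X=\Gamma\backslash\hh_g\to X^*$ be the Satake compactification. Its boundary $B$ is the union of smooth strata $X_1,\ldots,X_g$. The stratum $X_r$ is a disjoint union of copies of $\Gamma_{g-r}(N)\backslash\hh_{g-r}$, and its codimension is
\[
b_r=g+(g-1)+\cdots+(g-r+1).
\]
We regard $V$ as a local system on $X$, and let $\IC$ be its intersection complex on $X^*$, normalized so that $\IC|_X=V$ in degree $0$. By Zucker's conjecture, proved by Looijenga \cite{Loo} and Saper--Stern \cite{SS}, we have $H^k_{(2)}(\Gamma,V)=H^k(X^*,\IC)$, compatibly with restriction to $X$. There is thus an exact sequence
\begin{equation}\label{eq:les}
H^k_B(X^*,\IC)\longrightarrow H^k_{(2)}(\Gamma,V)\longrightarrow H^k(\Gamma,V)\longrightarrow H^{k+1}_B(X^*,\IC).
\end{equation}
Let $i_r$ be the inclusion of $X_r$. The group $H^k_B(X^*,\IC)$ has a filtration whose graded pieces are subquotients of the groups $H^k(X_r,i_r^!\IC)$. The cosupport condition for the intersection complex says that
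\begin{equation}\label{eq:cosupport}
\mathcal H^q(i_r^!\IC)=0\qquad\text{for }q\leq b_r.
\end{equation}
This already recovers the known range, which we need in genus $g-1$.

\begin{lemma}\label{lem:old}
If $h\geq1$ and $\nu\neq0$, then $H^k(\Gamma_h(N),V_\nu)=0$ for $k<h$.
\end{lemma}

\begin{proof}
For $h=1$, this holds because $\Gamma_1(N)$ is Zariski dense in $\SL_2$. For $h\geq2$, apply the above in genus $h$. By \eqref{eq:cosupport}, the group $H^{k+1}_B(X^*,\IC)$ vanishes for $k<h$. So does $H^k_{(2)}(\Gamma_h(N),V_\nu)$, by Proposition \ref{prop:L2}. Now use \eqref{eq:les}.
\end{proof}

By \eqref{eq:les}, Theorem \ref{thm:L2} will follow once we show that $H^k(X_r,i_r^!\IC)=0$ for all $r\geq1$ and $k\leq2g-1$. For $r\geq2$, this follows from \eqref{eq:cosupport}, since $b_r\geq2g-1$. It remains to treat $r=1$.

\subsection{The first boundary stratum}

\begin{proposition}
We have $H^k(X_1,i_1^!\IC)=0$ for $k\leq2g-1$.
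\end{proposition}

\begin{proof}
On $X\cup X_1$, the complex $\IC$ is the truncation $\tau_{\leq g-1}Rj_*V$. The triangle relating $i_1^!\IC$, $\IC$ and $Rj_*V$ gives
\[
\mathcal H^{q+1}(i_1^!\IC)=\begin{cases}i_1^*R^qj_*V&\text{if }q\geq g,\\0&\text{if }q<g.\end{cases}
\]
The parabolic subgroup attached to a component of $X_1$ has Levi factor $\GL_1\times\Sp_{2g-2}$. The Lie algebra $\fn$ of its unipotent radical is a Heisenberg algebra of dimension $2g-1$. On this component, $i_1^*R^qj_*V$ is the local system attached to the representation $H^q(\fn,V)$ of $\Sp_{2g-2}$; see \cite{LR}. It therefore suffices to prove that
\begin{equation}\label{eq:need}
H^p\big(\Gamma_{g-1}(N),H^q(\fn,V_\lambda)\big)=0\qquad\text{for }q\geq g\text{ and }p+q\leq2g-2.
\end{equation}

Kostant's theorem \cite{Kos} describes these coefficients. For $1\leq i\leq g$, both $H^{i-1}(\fn,V_\lambda)$ and $H^{2g-i}(\fn,V_\lambda)$ are irreducible representations of $\Sp_{2g-2}$. Their infinitesimal character is obtained by deleting the $i$th entry of $(\lambda_1+g,\ldots,\lambda_g+1)$, so their highest weight is
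\[
(\lambda_1+1,\ldots,\lambda_{i-1}+1,\lambda_{i+1},\ldots,\lambda_g).
\]
This weight is nonzero when $i\geq2$. In \eqref{eq:need} we have $q=2g-i$ with $2\leq i\leq g$, and $p\leq g-2$. Hence \eqref{eq:need} follows from Lemma \ref{lem:old} with $h=g-1$.
\end{proof}

This completes the proof of Theorems \ref{thm:structure} and \ref{thm:L2}.

\section{Modular forms of singular weight}\label{sec:forms}

Throughout this section, $g\geq3$. Put $m=a+g$ and $\rho=\Sym^m\otimes\det$. We view $\Sym^m\cc^g$ as the space of forms of degree $m$ in the standard basis vectors $e_1,\ldots,e_g$, and write $\e(z)=\exp(2\pi iz)$. An element $f\in M_a(\Gamma)$ is a holomorphic function $\hh_g\to\Sym^m\cc^g$ with
\[
f(\gamma Z)=\rho(CZ+D)f(Z)\qquad\text{for }\gamma=\begin{pmatrix}A&B\\C&D\end{pmatrix}\in\Gamma.
\]
If $\Gamma\supset\Gamma_g(\ell)$, then $f$ has a Fourier expansion $\sum_Tf_T\,\e(\tr TZ)$, where $T$ is positive semidefinite and $\ell T$ is half-integral. Embed $\GL_g(\zz)$ in $\Gamma_g$ by $u\mapsto\mathrm{diag}({}^tu^{-1},u)$. Then
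\begin{equation}\label{eq:GL}
f_{uT\,{}^tu}=\rho(u)f_T\qquad\text{for }u\in\GL_g(\zz)\cap\Gamma.
\end{equation}

\subsection{The Fourier coefficients}
The following lemma is a case of the theorem that forms of small weight are singular \cite{Fre,Wei}. In our setting it has a short proof.

\begin{lemma}\label{lem:singular}
If $f\in M_a(\Gamma)$, then $f_T=0$ whenever $\det T\neq0$.
\end{lemma}

\begin{proof}
Since $\fp^+\cong\Sym^2\cc^g$, the determinant of a symmetric matrix gives an element $\mathbf D\in\Sym^g\fp^+$ on which $K$ acts by $\det^2$. The image under $\mathbf D$ of the lowest $K$-type of $\pi_a$ is either zero or a $K$-type of highest weight $(a+g+1,1,\ldots,1)+(2,\ldots,2)$. In \eqref{eq:Ktypes}, the latter would require $n_2=\cdots=n_g=2$ and $2n_1+n_2+\cdots+n_g=2$. This is impossible for $g\geq3$, so $\mathbf Df=0$.

In classical terms, $\fp^+$ acts by the Maass--Shimura operators. Hence $\mathbf Df$ is a polynomial in the entries of $(\operatorname{Im}Z)^{-1}$ with holomorphic coefficients, and its constant term is a nonzero multiple of $\sum_T\det(T)f_T\,\e(\tr TZ)$. The entries of $(\operatorname{Im}Z)^{-1}$ on and above the diagonal are algebraically independent over the holomorphic functions; see \cite[Sections 12--13]{Shi} for these facts. So the constant term vanishes.
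\end{proof}

The groups $\Gamma_g(\ell)$ and $\Gamma_{g,0}(\ell)$ are normalized by $\GL_g(\zz)$, which therefore acts on their modular forms.

\begin{lemma}\label{lem:normal}
Let $\Gamma$ be $\Gamma_g(\ell)$ or $\Gamma_{g,0}(\ell)$, and let $0\neq f\in M_a(\Gamma)$. Let $r$ be the largest rank of a matrix $T$ with $f_T\neq0$. After replacing $f$ by a translate under $\GL_g(\zz)$, there is a matrix $S$ of size $g-1$ and rank $r$ such that
\[
T_0=\begin{pmatrix}S&0\\0&0\end{pmatrix}\quad\text{satisfies}\quad0\neq f_{T_0}\in\Sym^m\langle e_1,\ldots,e_{g-1}\rangle.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:singular} we have $r<g$. Moving a primitive null vector to $e_g$, we obtain $T_0$ of the stated form with $f_{T_0}\neq0$. For $v\in\ell\zz^{g-1}$, let $u$ fix $e_1,\ldots,e_{g-1}$ and send $e_g$ to $e_g+v$. Then $u\in\Gamma$ and $uT_0\,{}^tu=T_0$. By \eqref{eq:GL}, the polynomial $f_{T_0}$ is invariant under all these substitutions, so it does not involve $e_g$.
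\end{proof}

\begin{corollary}\label{cor:Gamma0}
We have $M_a(\Gamma_{g,0}(\ell))=0$ for all $a$ and $\ell$.
\end{corollary}

\begin{proof}
Otherwise, take $f$ and $T_0$ as in Lemma \ref{lem:normal}. The reflection $u=\mathrm{diag}(1,\ldots,1,-1)$ lies in $\Gamma_{g,0}(\ell)$ and fixes $T_0$. It acts on $f_{T_0}$ by $\det u=-1$, contradicting \eqref{eq:GL}.
\end{proof}

\subsection{Vanishing at principal level}
For $\ell\geq3$ the reflection above is not available. We replace it by an argument at a single prime.

\begin{proposition}\label{prop:vanish}
If $-1$ is a square modulo $\ell$, then $M_a(\Gamma_g(\ell))=0$ for all $a$.
\end{proposition}

\begin{proof}
Suppose that $M_a(\Gamma_g(\ell))\neq0$, and take $f$, $r$, $S$ and $T_0$ as in Lemma \ref{lem:normal}. We will show that $\ell$ is divisible by $4$ or by a prime congruent to $3$ modulo $4$.

\emph{Step 1: a Fourier--Jacobi coefficient of $f$ is a theta series.}
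Let $W=\qq^{g-1}/\ker S$, with the positive definite quadratic form $Q(x)={}^txSx$. A positive semidefinite rational matrix of rank at most $r$ with upper left block $S$ has the form
\[
T_x=\begin{pmatrix}S&Sx\\{}^txS&Q(x)\end{pmatrix}
\]
for a unique $x\in W$. Choose a linear functional $\xi$ on $\Sym^m\cc^g$ that kills all multiples of $e_g$ and satisfies $\xi(f_{T_0})\neq0$. Define a nonzero function on $W$ by $\phi(x)=\xi(f_{T_x})$.

The support of $\phi$ lies in a lattice, since $\ell T_x$ must be half-integral. Next, observe that
\begin{equation}\label{eq:xi}
\xi\circ\rho\begin{pmatrix}1_{g-1}&0\\ *&d\end{pmatrix}=d\cdot\xi.
\end{equation}
For $y\in\ell\zz^{g-1}$, the matrix $u=\left(\begin{smallmatrix}1&0\\{}^ty&1\end{smallmatrix}\right)$ lies in $\Gamma_g(\ell)$ and satisfies $uT_x\,{}^tu=T_{x+y}$. By \eqref{eq:GL} and \eqref{eq:xi}, the function $\phi$ is invariant under translation by a lattice.

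Write $Z=\left(\begin{smallmatrix}Z'&z\\{}^tz&\tau\end{smallmatrix}\right)$ with $\tau\in\hh_1$. The coefficient of $\e(\tr SZ')$ in $\xi(f(Z))$ is
\[
\theta_\phi(\tau,z)=\sum_{x\in W}\phi(x)\,\e\big(Q(x)\tau+2\,{}^txSz\big).
\]
Let $\gamma\in\SL_2(\zz)$ be congruent to the identity modulo $\ell$, with bottom row $(c,d)$. Embed it in $\Gamma_g(\ell)$ by letting it act on the last symplectic plane. The transformation law of $f$, together with \eqref{eq:xi}, gives
\begin{equation}\label{eq:jacobi}
\theta_\phi\Big(\gamma\tau,\frac z{c\tau+d}\Big)=(c\tau+d)\,\e\Big(\frac{c\,{}^tzSz}{c\tau+d}\Big)\,\theta_\phi(\tau,z).
\end{equation}
For $\gamma$ in a sufficiently small congruence subgroup, the theta transformation formula gives the same identity with $(c\tau+d)^{r/2}$, times a root of unity, in place of the first factor $c\tau+d$. Since $\theta_\phi\neq0$, we conclude that $r=2$.

\emph{Step 2: the choice of a prime.}
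We may now identify $W$ with an imaginary quadratic field $E$, so that $Q(x)=\alpha x\bar x$ for some positive $\alpha\in\qq$. Let $\chi=\prod_v\chi_v$ be the quadratic id\`ele class character of $E$. Since $\chi_\infty(-1)=-1$, there is a prime $p$ with $\chi_p(-1)=-1$. This prime ramifies in $E$. Moreover, $-1$ is not a square in $\qq_p$, so $p=2$ or $p\equiv3\pmod4$.

Regard $\phi$ as a Schwartz--Bruhat function on the finite ad\`eles of $E$. The map $\phi\mapsto\theta_\phi$ is injective. Under it, the weight one action of $\SL_2(\zz)$ on theta series corresponds to the Weil representation $\bigotimes_q\omega_q$ of $\prod_q\SL_2(\zz_q)$; see \cite{Weil} and \cite[Section 4.8]{Bump}. We use the following formulas for $\omega_p$, which acts on the variable $x\in E_p$. Here $\psi$ is an additive character of $\qq_p$ with kernel $\zz_p$.
\begin{enumerate}
\item The matrix $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ acts by multiplication by $\psi(bQ(x))$.
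\item Up to a nonzero scalar, the matrix $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ acts by the Fourier transform for the pairing $\psi(\alpha\operatorname{Tr}(x\bar y))$.
\item The matrix $-1$ sends $\phi(x)$ to $\chi_p(-1)\phi(-x)$.
\end{enumerate}
By \eqref{eq:jacobi} and strong approximation, $\phi$ is fixed by the normal subgroup $K_p\subset\SL_2(\zz_p)$ of matrices congruent to the identity modulo $\ell$. Fixing the other variables, we obtain a nonzero $K_p$-invariant function $\phi_p$ on $E_p$.

\emph{Step 3: the local obstruction.}
By (1), the function $\phi_p$ is supported on
\[
\Lambda=\{x\in E_p:\ell\alpha x\bar x\in\zz_p\}.
\]
Because $K_p$ is normal, (2) shows that the Fourier transform of $\phi_p$ is supported on $\Lambda$ as well. So $\phi_p$ is invariant under translation by the dual lattice $\Lambda^\vee$. As $\phi_p\neq0$, this forces $\Lambda^\vee\subset\Lambda$.

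Let $\OO_p$ be the ring of integers of $E_p$ and $\fd$ its different. Since $E_p/\qq_p$ is ramified, $\Lambda$ is the fractional ideal with $\Lambda^2=(\ell\alpha)^{-1}\OO_p$. Hence
\[
\Lambda^\vee=\alpha^{-1}\fd^{-1}\Lambda^{-1}=\ell\,\fd^{-1}\Lambda,
\]
and so $\fd$ divides $\ell$. If $p$ is odd, it follows that $p$ divides $\ell$, and we are done.

Suppose that $p=2$ and $4\nmid\ell$. The different of a ramified quadratic extension of $\qq_2$ is divisible by $2$, so $\fd=\ell\OO_p=2\OO_p$ and $\Lambda^\vee=\Lambda$. Then $\phi_p$ is a multiple of the characteristic function of $\Lambda$, and in particular it is even. By (3), the element $-1\in K_2$ sends $\phi_p$ to $-\phi_p$. This contradiction shows that $4$ divides $\ell$.
\end{proof}

\subsection{Existence at principal level}

\begin{proposition}\label{prop:exist}
If $-1$ is not a square modulo $\ell$, then $M_a(\Gamma_g(\ell))\neq0$ whenever $6$ divides $a+g$.
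\end{proposition}

\begin{proof}
The level $\ell$ has a divisor $\delta$ that is either $4$ or a prime congruent to $3$ modulo $4$. Let $\OO\subset\cc$ be the ring of integers of $\qq(\sqrt{-\delta})$. With the quadratic form $x\bar x$, it is an even lattice of level $\delta$, and its dual lattice is $\OO/\sqrt{-\delta}$. For $h\in(\OO/\sqrt{-\delta})^g$, put
\[
f_h(Z)=\sum_{x\in h+\OO^g}x^m\,\e({}^t\bar xZx)\ \in\ \Sym^m\cc^g.
\]
The polynomial $x\mapsto x^m$ is holomorphic in $x$, hence pluriharmonic. By the transformation formula for theta series with pluriharmonic coefficients \cite{Fre}, each $f_h$ is a modular form of weight $\rho$ for $\Gamma_g(\delta)$, and $\Gamma_g$ preserves the span of the $f_h$.

Take $h=e_1/\sqrt{-\delta}$. The Fourier coefficient of $f_h$ at $\mathrm{diag}(1/\delta,0,\ldots,0)$ is $\sum_u(uh)^m$, where $u$ runs over the units of $\OO$ congruent to $1$ modulo $\sqrt{-\delta}$. These units form a group of order $3$, $2$ or $1$, according as $\delta=3$, $\delta=4$ or $\delta>4$. Since $6$ divides $m$, the coefficient is nonzero.

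It remains to check that every $f_h$ is square-integrable on a Siegel set. There, $\operatorname{Re}Z$ is bounded and $Y=\operatorname{Im}Z$ is Minkowski reduced, with diagonal entries $y_1\leq\cdots\leq y_g$ bounded away from zero. The matrix $Y$ is comparable to its diagonal, and $|Y_{ij}|\leq y_i/2$ for $i<j$. The term $x=0$ of $f_h$ vanishes, so for some $\epsilon>0$ we have
\[
\|\rho(Y^{1/2})f_h(Z)\|^2\ll\det Y\Big(\sum_{x\neq0}|Y^{1/2}x|^m\exp(-2\pi|Y^{1/2}x|^2)\Big)^2\ll y_1\cdots y_g\exp(-\epsilon y_1).
\]
The invariant measure is $(\det Y)^{-g-1}$ times Lebesgue measure. Integrating out the off-diagonal entries of $Y$ contributes at most $\prod_iy_i^{g-i}$. We are left with
\[
\int_{1\ll y_1\leq\cdots\leq y_g}\exp(-\epsilon y_1)\prod_{i=1}^gy_i^{-i}\,dy_i,
\]
which is finite.
\end{proof}

\begin{remark}
The proof shows that $M_a(\Gamma_g(\ell))\neq0$ for every $a\geq0$ if $\ell$ has a prime factor $p>3$ with $p\equiv3\pmod4$. For such levels, stability fails in degree $g$ even with constant coefficients.
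\end{remark}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

Put $n=g-2$ and $\kappa=2(a+g)$, so that $\kappa\geq12$ and $4\mid\kappa$. Let $\fq$ be the $\theta$-stable parabolic subalgebra defined by $(1,0,\ldots,0,-1)$. Its Levi subgroup is $L=\U(1,1)\times\Sp_{2n}(\rr)$. By \eqref{eq:VZ} and \eqref{eq:d}, the nontrivial representation $A_\fq(\lambda)$ has nonzero cohomology in degree $d(\fq)=2g-2$. In view of \eqref{eq:BC} and Theorem \ref{thm:L2}, it suffices to prove the following.

\begin{proposition}
The representation $A_\fq(\lambda)$ occurs discretely in $L^2(\Gamma_g\backslash G)$.
\end{proposition}

\begin{proof}
We first choose a cusp form. The form $\Delta E_4^{(\kappa-12)/4}$ has weight $\kappa$ and is positive on the imaginary axis, so its Mellin transform does not vanish at $\kappa/2$. Hence some cuspidal eigenform of weight $\kappa$ and level one has nonzero central $L$-value. Let $\sigma$ be the corresponding unitary cuspidal representation of $\GL_2$, so that $L(\sigma,1/2)\neq0$.

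Let $P$ be the standard parabolic subgroup of $\Sp_{2g}$ with Levi factor $\GL_1^n\times\GL_2$. For $\bs=(s_1,\ldots,s_n,t)$, let $I(\bs)$ be the representation obtained by normalized induction from
\[
|\cdot|^{s_1}\otimes\cdots\otimes|\cdot|^{s_n}\otimes\sigma|\det|^t.
\]
The point $\bs_0=(n,n-1,\ldots,1,1/2)$ lies in the open positive chamber, and $\sigma_\infty$ is tempered. So $I_\infty(\bs_0)$ has a unique irreducible quotient, and all of its standard intertwining integrals converge.

This quotient is $A_\fq(\lambda)$. Indeed, by \cite[Theorem 6.16]{VZ}, the Langlands data of $A_\fq(\lambda)$ consist of the centralizer of a maximal split torus of $L$, a discrete series representation, and the half sum of the positive restricted roots of $L$. Here the centralizer is $\GL_1(\rr)^n\times\GL_2(\rr)$ and the half sum is $\bs_0$. The infinitesimal character $(\kappa/2,\kappa/2-1,n,\ldots,1)$ shows that the discrete series of $\GL_2(\rr)$ has weight $\kappa$. The lowest $K$-type $(\kappa/2,0,\ldots,0,-\kappa/2)$ shows that the sign characters on the factors $\GL_1(\rr)$ are trivial.

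Let $E(\varphi,\bs)$ be the Eisenstein series of a standard section $\varphi$ of $I(\bs)$ that is spherical at all finite places. Its constant terms along the parabolic subgroups associated with $P$ are sums of terms indexed by Weyl elements $w$ \cite[II.1.7]{MW}. By the Gindikin--Karpelevich formula, the term of $w$ is the archimedean intertwining operator, applied to $\varphi$, multiplied by $\prod_\beta r_\beta(\bs)$. The product runs over the positive relative roots $\beta$ with $w\beta<0$. Writing $\eta_1,\ldots,\eta_n,\eta$ for the coordinates on the center of the Levi factor, the factors are
\begin{align*}
r_{\eta_i\pm\eta_j}&=\frac{\zeta(s_i\pm s_j)}{\zeta(s_i\pm s_j+1)},&
r_{2\eta_i}&=\frac{\zeta(s_i)}{\zeta(s_i+1)},\\
r_{\eta_i\pm\eta}&=\frac{L(\sigma,s_i\pm t)}{L(\sigma,s_i\pm t+1)},&
r_{2\eta}&=\frac{L(\sigma,t)\,\zeta(2t)}{L(\sigma,t+1)\,\zeta(2t+1)}.
\end{align*}
At $\bs_0$, every denominator is an absolutely convergent Euler product. Every factor in a numerator is such a product, or $L(\sigma,1/2)$, or $\zeta(1)$. Thus no $r_\beta$ vanishes at $\bs_0$, and $r_\beta$ has a pole there exactly when $\beta$ belongs to
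\[
\Sigma=\{\eta_1-\eta_2,\ \ldots,\ \eta_{n-1}-\eta_n,\ 2\eta_n,\ 2\eta\}.
\]
(For $n=0$, this means $\Sigma=\{2\eta\}$.) The poles are simple and lie along $n+1$ independent hyperplanes. Let $F(\bs)$ be the product of their equations.

The singularities of an Eisenstein series are those of its constant terms \cite[I.4.10 and IV.1.9]{MW}. Hence $F(\bs)E(\varphi,\bs)$ is holomorphic at $\bs_0$. Let $E^*(\varphi)$ be its value there. Only the elements $w$ that make every root in $\Sigma$ negative contribute to the constant terms of $E^*(\varphi)$, and their exponents $w\bs_0$ are distinct. The longest element contributes a nonzero term for suitable $\varphi$, so $E^*\neq0$.

Now $\Sigma$ is a basis of the space spanned by the relative roots, and $\bs_0$ is a combination of its elements with strictly positive coefficients. So if $w$ contributes, then $w\bs_0$ is a strictly positive combination of a spanning set of negative roots. Every simple root therefore occurs in $w\bs_0$ with a strictly negative coefficient. By Langlands's criterion \cite[I.4.11]{MW}, the form $E^*(\varphi)$ is square-integrable.

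We have obtained a nonzero map of $(\fg,K)$-modules from $I_\infty(\bs_0)$ to the square-integrable automorphic forms on $\Gamma_g\backslash G$. Its image is unitary, hence semisimple, and so it is the unique irreducible quotient $A_\fq(\lambda)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:Ag}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorems \ref{thm:structure} and \ref{thm:sharp} give $g\leq s(\Gamma)\leq2g-2$ for every $\Gamma$. This proves the theorem for $g=2$, so assume $g\geq3$. By Theorem \ref{thm:structure}, we have $s(\Gamma)=g$ if some $M_a(\Gamma)$ is nonzero, and $s(\Gamma)=2g-2$ otherwise. This is (a). Part (b) follows from Propositions \ref{prop:vanish} and \ref{prop:exist}, together with the inclusion $M_a(\Gamma)\subset M_a(\Gamma_g(\ell))$ for $\Gamma\supset\Gamma_g(\ell)$. Part (c) follows from Corollary \ref{cor:Gamma0}.
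\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Ag}]
We have $H^k(\A_g,\cc)=H^k(\Gamma_g,\cc)$. So the first assertion follows from Theorem \ref{thm:main}(b) with $\ell=1$, and the last from Theorem \ref{thm:sharp} with $a=0$.

Let $H$ be the standard representation of $\Sp_{2g}$. The Leray spectral sequence of $\X_g^n\to\A_g$ has
\[
E_2^{p,q}=H^p\Big(\Gamma_g,{\textstyle\bigwedge^q}(H^{\oplus n})\Big)=R^p\otimes\Big({\textstyle\bigwedge^q}(H^{\oplus n})\Big)^{\Sp_{2g}}\qquad\text{for }p<2g-2.
\]
By the first fundamental theorem of invariant theory, the invariants are generated in degree $2$. The generators are the restrictions to a fiber of the classes of the Poincar\'e bundle, pulled back along the maps $\X_g^n\to\X_g^2$ given by two coordinates, possibly equal. Thus, in total degree less than $2g-2$, the $E_2$ page is spanned by products of these divisor classes and the $c_i$. The same products then span $H^k(\X_g^n,\cc)$.
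\end{proof}

\begin{thebibliography}{99}

\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem{Bor74} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 235--272.

\bibitem{Bor81} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. \textbf{14}, Birkh\"auser, 1981, 21--55.

\bibitem{BC} A. Borel and W. Casselman, \emph{$L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. \textbf{50} (1983), 625--647.

\bibitem{Bump} D. Bump, \emph{Automorphic forms and representations}, Cambridge Stud. Adv. Math. \textbf{55}, Cambridge Univ. Press, 1997.

\bibitem{CPT} S. Canning, D. Petersen and O. Ta\"ibi, \emph{The low degree cohomology of compactifications of $A_g$}, preprint, 2026.

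\bibitem{Fra} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{31} (1998), 181--279.

\bibitem{Fre} E. Freitag, \emph{Singular modular forms and theta relations}, Lecture Notes in Math. \textbf{1487}, Springer, 1991.

\bibitem{Gro} H. Grobner, \emph{Residues of Eisenstein series and the automorphic cohomology of reductive groups}, Compos. Math. \textbf{149} (2013), 1061--1090.

\bibitem{How} R. Howe, \emph{Automorphic forms of low rank}, in Noncommutative harmonic analysis and Lie groups, Lecture Notes in Math. \textbf{880}, Springer, 1981, 211--248.

\bibitem{HT} K. Hulek and O. Tommasi, \emph{The topology of $\A_g$ and its compactifications}, with an appendix by O. Ta\"ibi, in Geometry of moduli, Abel Symp. \textbf{14}, Springer, 2018, 135--193.

\bibitem{Kim} H. Kim, \emph{The residual spectrum of $\Sp_4$}, Compositio Math. \textbf{99} (1995), 129--151.

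\bibitem{Kos} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. (2) \textbf{74} (1961), 329--387.

\bibitem{LS} J.-S. Li and B. Sun, \emph{Low degree cohomologies of congruence groups}, Sci. China Math. \textbf{62} (2019), 2287--2308.

\bibitem{Loo} E. Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. \textbf{67} (1988), 3--20.

\bibitem{LR} E. Looijenga and M. Rapoport, \emph{Weights in the local cohomology of a Baily--Borel compactification}, in Complex geometry and Lie theory, Proc. Sympos. Pure Math. \textbf{53}, Amer. Math. Soc., 1991, 223--260.

\bibitem{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. \textbf{113}, Cambridge Univ. Press, 1995.

\bibitem{Pet} D. Petersen, \emph{Cohomology of local systems on the moduli of principally polarized abelian surfaces}, Pacific J. Math. \textbf{275} (2015), 39--61.

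\bibitem{SS} L. Saper and M. Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. (2) \textbf{132} (1990), 1--69.

\bibitem{Shi} G. Shimura, \emph{Arithmeticity in the theory of automorphic forms}, Math. Surveys Monogr. \textbf{82}, Amer. Math. Soc., 2000.

\bibitem{Tsh} B. Tshishiku, \emph{Borel's stable range for the cohomology of arithmetic groups}, J. Lie Theory \textbf{29} (2019), 1093--1102.

\bibitem{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. \textbf{53} (1984), 51--90.

\bibitem{Weil} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

\bibitem{Wei} R. Weissauer, \emph{Vektorwertige Siegelsche Modulformen kleinen Gewichtes}, J. Reine Angew. Math. \textbf{343} (1983), 184--202.

\end{thebibliography}

\end{document}
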